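\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}

\title{A limit law for the Betti numbers of moduli of one-dimensional sheaves on the plane, and the conifold gap in the Nekrasov--Shatashvili limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limiting shape of the Betti numbers of Le Potier's moduli spaces of one-dimensional sheaves of degree $d$ on the projective plane. They spread over a window of width $d\log d$ about the middle degree and follow the logistic distribution, which is the law of the area enclosed by a Brownian loop. The proof expresses the Poincar\'e polynomials through lattice walks counted by area and obtains the moments from a $q$-shifted functional equation. The same representation proves, to all orders, the conifold gap predicted for the Nekrasov--Shatashvili free energy of local $\PP^2$.
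\end{abstract}

\section{Introduction}

Hausel and Rodriguez-Villegas \cite{HRV} observe that the Betti numbers of large moduli spaces, suitably rescaled, tend to trace out a continuous curve, and they meet the normal, Gumbel and Airy distributions in their examples. An earlier instance is Reineke's Airy law for noncommutative Hilbert schemes \cite{Rei}. Recently Choi and Kiem \cite{CK} proved a Gaussian law for $\overline{\mathcal M}_{0,n}$ and examined how far it extends to other moduli spaces. This paper solves the shape problem for Le Potier's spaces $\mathcal M_{d,\chi}$ of one-dimensional sheaves on $\PP^2$ \cite{LP}. Their Betti numbers are known in cohomological degrees of order $d$, where they stabilise (see e.g.\ \cite{Yuan}), and Bousseau \cite{Bou} gives an algorithm for each fixed $d$. Neither describes the degrees near $d^2$, which carry almost all of the cohomology.

The same numbers are the refined genus zero Gopakumar--Vafa invariants of local $\PP^2$. Their generating function is the Nekrasov--Shatashvili free energy. Huang and Klemm \cite{HK}, see also Krefl and Walcher \cite{KW}, compute it from a holomorphic anomaly equation and a conjectural boundary condition, the \emph{conifold gap}. Bousseau, Fan, Guo and Wu \cite{BFGW} prove the anomaly equation, and Brini \cite{Bri} proves the gap for the unrefined free energy, which is a different series. We know of no earlier proof of the gap in the Nekrasov--Shatashvili limit, and we give one here.

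Our computation of the area moments in Lemma \ref{lem:pump} follows Schwerdtfeger's work \cite{Sch} on the area under lattice paths. There the area enters a linear functional equation as a $q$-shift of a catalytic variable, and that variable serves to eliminate the additional unknown series. Differentiating at $q=1$ leads to the same linear problem for every moment, and the dominant terms obey a closed recursion which identifies the limit law. We derive from Bousseau's algorithm a single equation with a $q$-shift, in which the rank of a sheaf is catalytic. Eliminating the unknown series leaves closed walks with three steps, counted by algebraic area. Their moments are computed recursively and carried back to the Betti numbers by singularity analysis.

\section{Statement of results}

For $d\ge1$ let $\mathcal M_{d,\chi}$ be the moduli space of semistable sheaves on $\PP^2$ with Hilbert polynomial $dn+\chi$. It is an irreducible projective variety of dimension $d^2+1$, smooth if $\gcd(d,\chi)=1$ \cite{LP}. Its intersection cohomology vanishes in odd degrees \cite{Bou} and has dimensions independent of $\chi$ \cite{MS}. We put
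\[
b_{d,j}=\dim IH^{2j}(\mathcal M_{d,\chi}),\qquad \Omega_d(v)=\sum_j b_{d,j}v^{2j-d^2-1},\qquad b_d=\Omega_d(1).
\]
In the coprime case these are ordinary Betti numbers. The random variable $J_d$ is defined by
\[
\PP\Big(J_d=j-\frac{d^2+1}{2}\Big)=\frac{b_{d,j}}{b_d}.
\]
Throughout, $q=v^2=e^{\hbar}$ and
\[
c(\nu)=\frac{\Gamma(3\nu+1)}{\Gamma(\nu+1)^3},\qquad \kappa=\frac{\sqrt3}{2\pi},\qquad \rho=\frac1{27}\exp\sum_{n\ge1}\frac{c(n)}{n\,27^n}=\frac{1}{18.31\ldots}.
\]

\begin{definition}
The logistic random variable $\Lambda$ has distribution function $1/(1+e^{-x})$. Its moment generating function is $\pi x/\sin\pi x$, so it is determined by its moments. Up to scale it is the algebraic area of a planar Brownian loop \cite{Levy}.
\end{definition}

\begin{theorem}\label{thm:law}
As $d\to\infty$ we have $b_d\sim\frac{4\pi^2}{9}\rho^{-d}d^{-3}(\log d)^{-2}$ and
\begin{equation}\label{eq:law}
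\frac{4\pi^2}{3}\,\frac{J_d}{d\log d}\stackrel{d}{\longrightarrow}\Lambda,
\end{equation}
with convergence of all moments. If $j=(d^2+1)/2+(x+o(1))\kappa^2d\log d$ with $x\ne0$, then
\begin{equation}\label{eq:local}
b_{d,j}\sim\frac{b_d}{\kappa^2 d\log d}\cdot\frac1{4\cosh^2(x/2)}.
\end{equation}
\end{theorem}

\noindent\textbf{Remark.} The growth of the total $b_d$ goes back to Klemm and Zaslow \cite{KZ}, see also \cite{DK}. The new statements are \eqref{eq:law} and \eqref{eq:local}.

\subsection*{Closed walks and the free energy}

Let $e_1,e_2,e_3$ be plane vectors with sum zero and with $\langle e_1,e_2\rangle=\langle e_2,e_3\rangle=\langle e_3,e_1\rangle=1$ for an alternating form. A walk with steps $s_1,\dots,s_n\in\{e_1,e_2,e_3\}$ has \emph{area} $\frac12\sum_{l<l'}\langle s_l,s_{l'}\rangle$. Let $N(i,j,k)$ be the sum of $q^{\text{area}}$ over the walks which use the three steps $i$, $j$ and $k$ times. By Lemma \ref{lem:pump} below,
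\[
N(n,n,n)=c(n)\mu(n),\qquad \mu(\nu)=\sum_{r\ge0}\mu_r(\nu)\hbar^{2r}=1+\frac{\nu^2}{8}\hbar^2+\dots,
\]
with polynomials $\mu_r$. Write $\vartheta=z\,d/dz$ and
\[
t_0=\log z+\sum_{n\ge1}\frac{c(n)}nz^n,\qquad A_0=\vartheta t_0,\qquad B_0=\sum_{n\ge0}\big(c(n)\log z+c'(n)\big)z^n,
\]
\[
t=\mu(\vartheta)t_0,\qquad A=\mu(\vartheta)A_0=\vartheta t,\qquad B=\mu(\vartheta)B_0 .
\]
The coefficients of $\hbar^{2r}$ are denoted by $t_r$, $A_r$ and $B_r$. Up to signs, the Nekrasov--Shatashvili free energy of \cite{BFGW} is
\begin{equation}\label{eq:F}
F(Q)=\sum_{d,\ell\ge1}\frac{(-1)^{(\ell-1)d}}{\ell^2}\,\frac{\hbar\,\Omega_d(v^\ell)}{v^\ell-v^{-\ell}}\,Q^{\ell d}.
\end{equation}
We set $G=(Q\,\partial_Q)^2F=\sum_rG_r(Q)\hbar^{2r}$. Our main tool is the following identity.

\begin{theorem}\label{thm:periods}
Under the substitution $Q=e^{t}$ we have
\begin{equation}\label{eq:periods}
3G(Q)+\log Q=\frac{B}{A}.
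\end{equation}
\end{theorem}

The function $B_0$ is holomorphic at the \emph{conifold point} $z=1/27$, see \eqref{eq:conn}. The vanishing period is
\[
a=\mu(\vartheta)a_0,\qquad a_0=\frac1{2\pi}\int_{1/27}^zB_0\,\frac{dz}{z}.
\]
By \eqref{eq:periods}, $2\pi a$ equals $3Q\partial_QF+\frac12t^2$ up to a constant depending on $\hbar$. Thus $a$ is dual to $t$. Order by order in $\hbar$ it is a local coordinate at the conifold point. The free energy in the conifold frame is the Legendre transform $F^c=\sum_rF^c_r(a)\hbar^{2r}$, defined by $\partial_aF^c=\frac{2\pi}3t$. Define numbers $\beta_j$ by $\frac{x/2}{\sinh(x/2)}=\sum_j\beta_jx^j/j!$.

\begin{theorem}[Conifold gap]\label{thm:gap}
We have
\begin{equation}\label{eq:gap}
t=\frac3{2\pi}\Big(a\log a+\sum_{r\ge1}\frac{(-1)^r\beta_{2r}\,\hbar^{2r}}{2r(2r-1)\,a^{2r-1}}\Big)+h(a,\hbar),
\end{equation}
where every $\hbar$-coefficient of $h$ is holomorphic at $a=0$. In particular, for $r\ge2$ and with the Bernoulli numbers $\mathsf B_{2r}$,
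\[
F^c_r(a)=-\frac{(1-2^{1-2r})\,|\mathsf B_{2r}|}{2r(2r-1)(2r-2)}\,\frac1{a^{2r-2}}+O(1)\qquad(a\to0).
\]
\end{theorem}

\noindent\textbf{Remark.} \textit{i)} Theorem \ref{thm:periods} is a form of the prediction of \cite{ACDKV} that quantum periods compute the free energy. The use of differential operators on classical periods appears in \cite{HKRS}. The transport of a three-term potential through a scattering diagram, used in Section \ref{sec:solve}, is an idea of \cite{CPS}, and its link with the series $t$ is studied in \cite{GRZZ}.

\noindent\textit{ii)} As a check, \eqref{eq:periods} gives
\[
G_0=3Q+\tfrac{45}2Q^2+244Q^3+\dots,\qquad G_1=\tfrac78Q+\tfrac{129}4Q^2+\dots.
\]
This agrees with $\mathcal M_{1,1}=\PP^2$, $\mathcal M_{2,1}=\PP^5$ and $b_3=27$.

\section{A functional equation for the Poincar\'e polynomials}

On the lattice $\ZZ\times\frac13\ZZ$ put $\langle m,m'\rangle=3(m_1'm_2-m_1m_2')$, and consider monomials with
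\[
X^mX^{m'}=v^{\langle m,m'\rangle}X^{m+m'}.
\]
Let $Y=X^{(0,1/3)}$ and $Q=Y^{-3}$. For real $x$ put $\varphi_x(m)=-(m_1x+m_2)$. We need the monoids
\[
C=\{m\in\ZZ^2:\varphi_0(m)\ge0,\ \varphi_1(m)\ge0\},\qquad C'=\{m\in\ZZ^2:|m_1|\le-m_2\}.
\]
The first is generated by $(-1,0)$ and $(1,-1)$. We work in the algebra of formal sums over $\mathbb Q(v)$ supported in finitely many translates of $C$. The constant term $\CT$ is a trace on it. The shear $\sigma(m)=(m_1,m_2-m_1)$ preserves the product of monomials and maps $C'$ into $C$. The quantum dilogarithm
\[
E(X)=\exp\sum_{\ell\ge1}\frac{(-1)^{\ell-1}X^\ell}{\ell(v^\ell-v^{-\ell})}
\qquad\text{satisfies}\qquad E(v^2X)=(1+vX)E(X).
\]

We recall Bousseau's scattering diagram in the region $U=\{(x,y):y>-x^2/2\}$. A \emph{ray} of class $m\in\ZZ^2\setminus\{0\}$ is a half-line of direction $-m$ which carries a scalar multiple $H$ of $X^m$. A path crossing it with velocity $\gamma$ picks up the factor $e^{\pm H}$, with the sign of $\langle\gamma,m\rangle$. Later factors are written to the left.

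The \emph{initial} rays start at the points $(n,-n^2/2)$, $n\in\ZZ$, and are tangent to the parabola. They have classes $\pm\ell(1,-n)$, $\ell\ge1$, and carry the terms of $\log E(X^{\pm(1,-n)})$. Wherever non-parallel rays meet, new rays are born, whose classes are sums of classes of the rays that meet. They are uniquely determined by \emph{consistency}: the product along a small loop about $(x,y)$ is $1$ in the completion with respect to $\varphi_x$. Every ray thus descends from initial rays through a finite tree of births.

\begin{theorem}[Bousseau \cite{Bou}, where $v$ is written $-q^{1/2}$]\label{thm:bou}
The elements carried by the vertical rays of abscissa $x$ add up to
\[
\sum_{(d,\chi):\ \chi/d=x+3/2}\ \sum_{\ell\ge1}\frac{(-1)^{(\ell-1)d}\,\Omega_d(v^\ell)}{\ell(v^\ell-v^{-\ell})}\,Q^{\ell d}.
\]
\end{theorem}

Let $H_I$ be the sum of these series over $x\in I$, and put $H=H_{[0,1)}$. For each $d$ exactly $d$ values of $\chi$ contribute to $H$, so that
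\begin{equation}\label{eq:HG}
\hbar\,QH'(Q)=G(Q).
\end{equation}

\begin{lemma}\label{lem:feq}
There is a series $\Theta$, supported in $C'$ and with constant term $1$, such that
\begin{equation}\label{eq:feq}
\sigma(\Theta)\,E(X^{(1,-1)})=e^{H}\,\Theta\,E(X^{(-1,0)})^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
\textit{Finiteness.} Along a ray of class $m$, the quantity $\varphi_x(m)$ grows by at least the horizontal distance travelled. It is zero at the start of an initial ray and additive at births, hence positive in $U$. The function $x^2+2y$ has derivative $2\varphi_x(m)$ along a ray, and it is at least $1/4$ where two non-parallel initial rays meet. It is therefore at least $1/4$ at every birth. Consequently an initial ray has $\varphi_x(m)\ge|m_1|/2$ whenever it takes part in a birth. So a non-initial ray with $\varphi_x(m)\le k$ at abscissa $x$ descends from at most $2k$ initial rays, all with $|m_1|\le2k$ and all starting within horizontal distance $k$. It follows that only finitely many rays of a given class meet a given vertical strip of finite width.

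\textit{Supports.} A ray which enters the strip $0<x<1$ from the left has $\varphi_0\ge0$ and $m_1<0$, so its class is in $C$. The same holds on the right, and by induction for rays born in the strip. Likewise, rays meeting $-1<x<0$ have $\varphi_{-1},\varphi_0\ge0$. A ray which crosses the line $x=0$ inside $U$ meets both strips, so its class is in $C'$. By induction the same is true for rays born on that line.

\textit{Products.} For generic $x$ let $T_x$ be the product along the vertical half-line from the parabola upwards. Modulo monomials of high order, only vertical rays are present far up in the strip. Consistency gives $T_{x'}=e^{H_{(x,x')}}T_x$ for $0<x<x'<1$. The one-sided limits at the integers exist coefficientwise, and $T_{1-}=e^{H_{(0,1)}}T_{0+}$.

In the limits at $x=0$ the first rays crossed are the initial rays from the origin. All the others meet the line $x=0$ inside $U$. Hence
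\[
T_{0+}=\Theta_+E(X^{(-1,0)})^{-1},\qquad T_{0-}=\Theta\,E(X^{(1,0)}),
\]
with $\Theta_+$ and $\Theta$ supported in $C'$. Consistency at the points of that line gives $\Theta_+=e^{H_{\{0\}}}\Theta$. Finally, the map $(x,y)\mapsto(x+1,y-x-\frac12)$ has linear part $\sigma$ and preserves the initial rays, hence the diagram. So $T_{1-}=\sigma(T_{0-})$, and \eqref{eq:feq} follows.
\end{proof}

Equation \eqref{eq:feq} is linear in $\Theta$. The variable $X^{(1,0)}$ is catalytic, commuting it with $Y$ is the $q$-shift, and $H$ is an additional unknown free of the catalytic variable.

\section{Moments of the area of a walk}

Removing the first step of a walk shows that $\mathcal N=\sum N(i,j,k)x_1^ix_2^jx_3^k$ satisfies the $q$-shifted linear equation
\[
\mathcal N(x_1,x_2,x_3)=1+x_1\mathcal N(x_1,vx_2,x_3/v)+x_2\mathcal N(x_1/v,x_2,vx_3)+x_3\mathcal N(vx_1,x_2/v,x_3).
\]
For $P(i,j,k)=N(i,j,k)\,i!j!k!/(i+j+k)!$ this reads
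\begin{equation}\label{eq:rec}
(i+j+k)P(i,j,k)=i\,v^{j-k}P(i-1,j,k)+j\,v^{k-i}P(i,j-1,k)+k\,v^{i-j}P(i,j,k-1).
\end{equation}
We differentiate at $q=1$ and keep the dominant terms, as in \cite{Sch}. For the square lattice, results of the following kind are in \cite{MN}.

\begin{lemma}\label{lem:pump}
Each coefficient $P_r=[\hbar^r]P$ is a polynomial in $i,j,k$, invariant under cyclic permutations and zero for odd $r$. The polynomial $\mu_r(\nu)=P_{2r}(\nu,\nu,\nu)$ has degree $2r$ and, for $r\ge1$, is divisible by $\nu^2$. Its leading coefficient $\lambda_r$ is given by
\begin{equation}\label{eq:lambda}
\sum_{r\ge0}\lambda_rx^{2r}=\frac{\sqrt3\,x/2}{\sin(\sqrt3\,x/2)}.
\end{equation}
\end{lemma}

\begin{proof}
We have $P_0=1$. For $r\ge1$ the coefficient of $\hbar^r$ in \eqref{eq:rec} has the form $\mathcal KP_r=R_r$, where
\[
\mathcal KP=i\big(P-P(i-1,j,k)\big)+j\big(P-P(i,j-1,k)\big)+k\big(P-P(i,j,k-1)\big).
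\]
By induction $R_r$ is a polynomial without constant term. The operator $\mathcal K$ multiplies a monomial by its degree, up to terms of lower degree. It is therefore invertible on the polynomials without constant term. The polynomial solution agrees with $P_r$ at all non-negative integer points, by induction on $i+j+k$. Cyclic symmetry is clear, and reversing a walk changes the sign of its area. Since $P(0,0,k)=1$, cyclic symmetry gives $\mu_r(0)=\mu_r'(0)=0$ for $r\ge1$.

For the leading term write $(i,j,k)=(\nu+\xi_1,\nu+\xi_2,\nu+\xi_3)$ with $\xi_1+\xi_2+\xi_3=0$. Give $\nu$, $\xi_s$ and $\hbar$ the weights $2$, $1$ and $-2$. Let $\nabla_s$ be the components of the gradient in the plane of $\xi$. With indices modulo $3$, equation \eqref{eq:rec} becomes
\[
\sum_s(\nu+\xi_s)\big(e^{D_s-\partial_\nu/3}-1\big)P=0,\qquad D_s=\frac\hbar2(\xi_{s+1}-\xi_{s+2})-\nabla_s .
\]
Each $D_s$ lowers the weight by one, $\sum_sD_s=0$ and $\sum_s\xi_sD_s=-\xi\cdot\nabla$. Hence the operator on the left equals
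\begin{equation}\label{eq:top}
-\nu\partial_\nu-\xi\cdot\nabla+\frac\nu2\Big(\Delta-\hbar\sum_s(\xi_{s+1}-\xi_{s+2})\nabla_s+\frac{3\hbar^2}4|\xi|^2\Big),
\end{equation}
which preserves the weight, plus terms which lower it.

At $\hbar=0$ the operator \eqref{eq:top} is triangular with respect to the ordinary degree, and injective on polynomials without constant term. By induction, $P_r$ therefore has weight at most $2r$. Moreover, the weight zero part of $P$ is the unique solution of \eqref{eq:top} that is homogeneous of weight zero and has constant term $1$.

The middle term in the bracket is an infinitesimal rotation and annihilates radial functions. Substituting $g(\nu)e^{p(\nu)|\xi|^2}$ leads to
\[
g'=2pg,\qquad \nu p'+2p=2\nu p^2+3\hbar^2\nu/8.
\]
With $\omega=\sqrt3\,\hbar/2$, these are solved by $g=\omega\nu/\sin\omega\nu$ and $p=(1-\omega\nu\cot\omega\nu)/(2\nu)$. Setting $\xi=0$ gives \eqref{eq:lambda}.
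\end{proof}

\section{Eliminating the unknown series: proof of Theorem \ref{thm:periods}}\label{sec:solve}

Take $e_1=(1,-\frac23)$, $e_2=(-1,\frac13)$, $e_3=(0,\frac13)$ and $W=X^{e_1}+X^{e_2}+X^{e_3}$. Then
\begin{equation}\label{eq:Wn}
W^n=\sum_{i+j+k=n}N(i,j,k)X^{ie_1+je_2+ke_3}.
\end{equation}
Let $\partial_s$ be the derivation $X^m\mapsto m_sX^m$. Let $[\,\cdot\,]_0$ extract the monomials with $m_1=0$.

\begin{lemma}\label{lem:normal}
For $T=\Theta E(X^{(-1,0)})^{-1}$ the conjugate $f=TWT^{-1}$ depends on $Y$ only, and $f=Y(1+O(Q))$. Furthermore
\begin{equation}\label{eq:berry}
\big[(\partial_1T)T^{-1}\big]_0=QH'(Q).
\end{equation}
\end{lemma}

\begin{proof}
We have $E(X^m)X^{m'}=X^{m'}E(v^{2\langle m,m'\rangle}X^m)$. Together with $E(v^2X)=(1+vX)E(X)$ this gives
\[
E(X^{(-1,0)})^{-1}\,W\,E(X^{(-1,0)})=W',\qquad E(X^{(1,-1)})\,W\,E(X^{(1,-1)})^{-1}=\sigma(W'),
\]
where
\[
W'=Y+X^{(1,-2/3)}+(v+v^{-1})X^{(0,-2/3)}+X^{(-1,-2/3)}.
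\]
So $f=\Theta W'\Theta^{-1}$. Conjugating $W$ by both sides of \eqref{eq:feq} yields $\sigma(f)=e^Hfe^{-H}$.

Suppose that $f$ contains monomials with a given $m_1\neq0$, and consider the largest $m_2$ among them. Conjugation by $e^H$ leaves this value unchanged, whereas $\sigma$ shifts it by $-m_1$. This is a contradiction, so $f=[f]_0$. The leading term $Y$ is read off from $f=\Theta W'\Theta^{-1}$.

For a derivation $\partial$ write $L_\partial(g)=[(\partial g)g^{-1}]_0$, and take $\partial=\partial_1+\partial_2$. This derivation annihilates $E(X^{(1,-1)})$ and satisfies $\partial\sigma=\sigma\partial_2$, while $\partial_2$ annihilates $E(X^{(-1,0)})$. So $L_\partial$ of the left side of \eqref{eq:feq} is $L_{\partial_2}(\Theta)=L_{\partial_2}(T)$. On the right side it is
\[
L_\partial(e^HT)=-QH'(Q)+L_{\partial_1}(T)+L_{\partial_2}(T).
\]
Comparing the two proves \eqref{eq:berry}.
\end{proof}

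Let $n,k\ge0$ be integers. We use \eqref{eq:Wn}, the trace property and $Y^kTY^{-k}=q^{k\partial_1}T$ to get
\begin{equation}\label{eq:key}
N(n,n,n+k)=\CT\big(Y^{-k}W^{3n+k}\big)=\CT\Big(\big[(q^{k\partial_1}T)T^{-1}\big]_0\,(f/Y)^k f^{3n}\Big).
\end{equation}
Fix $n$ and expand in $\hbar$. The coefficients on the left are polynomials in $k$ by Lemma \ref{lem:pump}. So are those on the right, to which only finitely many monomials contribute. We may therefore differentiate \eqref{eq:key} at $k=0$.

By the cyclic symmetry of $P$, the derivative of the left side is $\frac13(c\mu)'(n)$. With \eqref{eq:berry} and \eqref{eq:HG} we obtain
\[
(c\mu)(n)=\CT f^{3n},\qquad (c\mu)'(n)=\CT\big((3G+3\log(f/Y))f^{3n}\big).
\]
The series $\Theta$ has now disappeared.

Put $z=f^{-3}=Q+O(Q^2)$, so that $3\log(f/Y)=\log(Q/z)$. By the invariance of residues, $\CT(g(Q)z^{-n})=[z^n]\,g(Q)\,\vartheta\log Q$ for every power series $g$. The first identity thus says $\vartheta\log Q=A$. Since $\mu(\vartheta)\log z=\log z$, this means $\log Q=t$. The second identity says
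\[
\big(3G+\log(Q/z)\big)A=\sum_n(c\mu)'(n)z^n=B-A\log z ,
\]
which is \eqref{eq:periods}. \qed

\section{The substitution at $q=1$}

Let $\Phi(\zeta)={}_2F_1(\frac13,\frac23;1;\zeta)$, $\zeta=27z$ and $w=-\log\zeta$, so that $\vartheta=-\partial_w$. The classical connection formula and the Wronskian give
\begin{equation}\label{eq:conn}
A_0=\Phi(\zeta),\qquad B_0=-\frac{\Phi(1-\zeta)}\kappa,\qquad \vartheta\frac{B_0}{A_0}=\frac1{(1-\zeta)A_0^2}.
\end{equation}
Near $w=0$ they also give
\begin{equation}\label{eq:A0}
A_0=-\kappa\,\Phi(1-e^{-w})\log w+(\text{holomorphic}).
\end{equation}

\begin{lemma}\label{lem:delta}
For some $\delta>0$ the inverse of $\zeta\mapsto Q=e^{t_0}$ extends from the origin to the domain
\[
\mathcal D=\{Q:\ |Q|<\rho+\delta,\ Q\ne\rho,\ |\arg(Q-\rho)|>\pi/4\}.
\]
It takes values in $\CC\setminus[1,\infty)$, where $A_0\neq0$. As $Q\to\rho$ in $\mathcal D$, the corresponding value $w_0$ of $w$ satisfies
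\begin{equation}\label{eq:w0}
w_0\sim\frac{1-Q/\rho}{\kappa L},\qquad L:=\log\frac1{w_0}\sim\log\frac1{1-Q/\rho}.
\end{equation}
\end{lemma}

\begin{proof}
The numbers $c(n)27^{-n}=(\frac13)_n(\frac23)_n/n!^2$ are the moments of a product of two independent beta variables. Hence $\Phi(\zeta)=\int_0^1(1-\zeta s)^{-1}d\pi(s)$ for a probability measure $\pi$, and $\Phi$ has no zeros in $\CC\setminus[1,\infty)$. The function
\[
Q_0(\zeta)=e^{t_0}=\frac1{27}\exp\int_0^1\log\frac{\zeta}{1-\zeta s}\,d\pi(s)
\]
is therefore locally biholomorphic there. It preserves the upper and the lower half-plane, and it is positive only on $(0,1)$, where it increases to $\rho$. Since $\Phi(\zeta)\sim K(-\zeta)^{-1/3}$ at infinity with $K>0$, it extends continuously to both sides of the slit and to $\infty$. Let $\Gamma$ be the compact set of these boundary values.

On $(1,\infty)$ the real and imaginary parts of $\Phi(\zeta+i0)$ are independent solutions of the hypergeometric equation. By \eqref{eq:A0} the imaginary part is $\pi\kappa\Phi(1-\zeta)>0$. The quotient of the real part by the imaginary part is thus monotone. It runs from $+\infty$ at $\zeta=1$ to $\cot(\pi/3)$ at infinity, so the real part is positive. It follows that $|Q_0(\zeta\pm i0)|$ is strictly increasing for $\zeta\ge1$, and $\Gamma$ meets the disc $|Q|\le\rho$ only in $\rho$.

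Integrating \eqref{eq:A0} gives
\begin{equation}\label{eq:tloc}
\log(\rho/Q_0)=\kappa w\big(\log(1/w)+O(1)\big).
\end{equation}
So $\Gamma$ leaves $\rho$ tangentially to $[\rho,\infty)$, and it avoids $\mathcal D$ when $\delta$ is small. Over the complement of $\Gamma$ the map $Q_0$ is proper, hence a covering. As $\mathcal D$ is simply connected, the inverse extends to it.

The only point of the closed slit plane which is mapped to $\rho$ is $\zeta=1$. Hence $w_0\to0$ as $Q\to\rho$, and \eqref{eq:w0} follows from \eqref{eq:tloc}.
\end{proof}

\section{Limit distribution of $J_d$: proof of Theorem \ref{thm:law}}

\begin{lemma}\label{lem:coef}
For every $r\ge0$,
\[
3[Q^d]G_r\sim\lambda_r\,\kappa^{2r-2}\rho^{-d}d^{2r-1}(\log d)^{2r-2}\qquad(d\to\infty).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:periods} we have $3G=(B-A\log z)/A-(t-\log z)$. The $\hbar$-coefficients of $A$, $B-A\log z$ and $t-\log z$ are holomorphic for $\zeta\in\CC\setminus[1,\infty)$. Solving $t=\log Q$ for $z$, order by order in $\hbar$, only requires divisions by $A_0$. By Lemma \ref{lem:delta}, each $G_r$ is holomorphic in $\mathcal D$. It remains to find its behaviour at $\rho$.

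For $r=0$, \eqref{eq:conn} and \eqref{eq:w0} give
\begin{equation}\label{eq:G0}
3QG_0'(Q)+1=\frac1{(1-\zeta)A_0^3}\sim\frac1{\kappa^2(1-Q/\rho)L^2}.
\end{equation}

For $r\ge1$, Lemma \ref{lem:pump} and \eqref{eq:A0} show that, as $w\to0$,
\[
A_r=\kappa\lambda_r(2r-1)!\,w^{-2r}\big(1+O(1/\log w)\big).
\]
They also show that $w^j\partial_w^jA_s=O(w^{-2s})$ unless $j=s=0$, and that $w^j\partial_w^jt_s=O(w^{1-2s})$ unless $s=0$ and $j\le1$. All derivatives of all $B_s$ are bounded.

Write the solution of $t=\log Q$ as $w=w_0(1+\sum_{r\ge1}\varepsilon_r\hbar^{2r})$, and expand $t$ by Taylor's formula at $w_0$. In the coefficient of $\hbar^{2r}$, the unknown $\varepsilon_r$ appears multiplied by $-w_0A_0\sim-\kappa w_0L$. By induction all other terms are $O(w_0^{1-2r})$. Hence
\[
\varepsilon_r=O(w_0^{-2r}/L).
\]
At fixed $Q$ it follows that, for $r\ge1$,
\[
[\hbar^{2r}]A=\kappa\lambda_r(2r-1)!\,w_0^{-2r}\big(1+O(1/L)\big),\qquad [\hbar^{2r}]B=O(w_0^{1-2r}).
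\]
The constant terms are $A_0\sim\kappa L$ and $B_0\to-1/\kappa$. In the expansion of $B/A$, the terms linear in the corrections to $A$ therefore dominate, and
\begin{equation}\label{eq:Gr}
3G_r\sim\frac{\lambda_r(2r-1)!}{\kappa^2L^2w_0^{2r}}\sim\lambda_r(2r-1)!\,\frac{\kappa^{2r-2}L^{2r-2}}{(1-Q/\rho)^{2r}}.
\end{equation}

We now use the transfer theorem \cite[Theorems VI.2 and VI.3]{FS}. If $g$ is holomorphic in $\mathcal D$ and $g\sim(1-Q/\rho)^{-\alpha}\log^{\beta}\frac1{1-Q/\rho}$ at $\rho$ with $\alpha>0$, then $[Q^d]g\sim\rho^{-d}d^{\alpha-1}(\log d)^\beta/\Gamma(\alpha)$. Applying it to \eqref{eq:G0} and \eqref{eq:Gr} proves the lemma.
\end{proof}

By \eqref{eq:F},
\begin{equation}\label{eq:cover}
[Q^d]G=d^2b_d\,\frac{\hbar/2}{\sinh(\hbar/2)}\,\mathbb E\big(e^{\hbar J_d}\big)+\sum_{\ell\mid d,\ \ell\ge2}\pm\frac{d^2}{\ell^2}\,\frac{\hbar\,\Omega_{d/\ell}(v^\ell)}{v^\ell-v^{-\ell}}.
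\end{equation}
At $\hbar=0$ this gives $d^2b_d\le|[Q^d]G_0|+\sum_{d'\le d/2}d'^2b_{d'}$. Since $\rho<1$, induction shows that $d^2b_d=O(\rho^{-d})$. Every $\hbar$-coefficient of the last sum in \eqref{eq:cover} is then $O(\rho^{-d/2})$ times a power of $d$, which is negligible.

Lemma \ref{lem:coef} with $r=0$ now gives the asymptotics of $b_d$. For general $r$ it gives
\[
\frac{\mathbb E(J_d^{2r})}{(2r)!}\sim\lambda_r(\kappa d\log d)^{2r},
\]
because the factor $(\hbar/2)/\sinh(\hbar/2)$ only contributes terms of lower order. The odd moments vanish by Poincar\'e duality. By \eqref{eq:lambda}, $(2r)!\lambda_r$ is the $2r$th moment of $\kappa\Lambda$. So all moments of $J_d/(\kappa^2d\log d)$ converge to those of $\Lambda$, which proves \eqref{eq:law}.

By the hard Lefschetz theorem, $b_{d,j}$ is a non-increasing function of $|j-(d^2+1)/2|$. If $0<\epsilon<|x|$, then $b_{d,j}$ lies between its averages over the two adjacent windows of length $\epsilon\kappa^2d\log d$. The asymptotics of these averages are given by \eqref{eq:law}. Letting $\epsilon\to0$ yields \eqref{eq:local}. \qed

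\section{The conifold gap: proof of Theorem \ref{thm:gap}}

Lemma \ref{lem:pump} gives the dominant term of $N(n,n,n)$ at each order in $\hbar$. For the gap we need all terms. We obtain them from the quantum Birkhoff normal form, a standard device of semiclassical analysis \cite{Sj}. Put $\hbar=-i\eta$.

\begin{lemma}\label{lem:EM}
There is a series $s(I)\in\CC[[I,\eta]]$, equal to $\sqrt3\,I$ up to terms of order at least two, with the following property. At each order in $\eta$, the asymptotic expansion of $27^{-\nu}N(\nu,\nu,\nu)$ for $\nu\to\infty$ is
\begin{equation}\label{eq:EM}
\frac3{2\pi}\Big(\int_0^\infty e^{-\nu s(I)}dI-\sum_{j\ge2}\frac{\beta_j\eta^j}{j!}\,\partial_I^{j-1}e^{-\nu s(I)}\Big|_{I=0}\Big).
\end{equation}
The integral is taken term by term, after the factor $e^{-\sqrt3\nu I}$ has been extracted.
\end{lemma}

\begin{proof}
Identify $X^{je_1+ke_2}$ with the function $e^{i(j\theta_1+k\theta_2)}$ on the torus. The product becomes the Moyal product $\star$ with $[\theta_1,\theta_2]=i\eta$, and $N(\nu,\nu,\nu)$ is the mean value of $W^{\star3\nu}$.

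The Moyal product is bidifferential. So each $\eta$-coefficient of $W^{\star3\nu}$ is a finite sum of powers $W^{3\nu-j}$, multiplied by polynomials in $\nu$ and trigonometric polynomials. The maximum $|W|=3$ is attained at three points. They are permuted by a translation which multiplies $W$ by a cube root of unity, so they contribute equally. In suitable linear symplectic coordinates $p=(p_1,p_2)$ at the origin,
\[
W=3-\sqrt3\,I+O(|p|^3),\qquad I=(p_1^2+p_2^2)/2.
\]

Give $p_1,p_2$ degree $1$, $\eta$ degree $2$ and $\nu$ degree $-2$. Then $\star$ is homogeneous, and the formal series $S=-3\log_\star(W/3)$ equals $\sqrt3\,I$ plus terms of degree at least $3$. Let $\mathcal G$ be the space of products of $e^{-\sqrt3\nu I}$ with sums of monomials in $\nu,\eta,p$ of non-negative degree, finitely many for each degree and each power of $\eta$. Termwise integration in $p$ maps $\mathcal G$ to $\CC((1/\nu))[[\eta]]$.

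Each $\eta$-coefficient of $\exp_\star(-\nu S)$ is $e^{-\nu S|_{\eta=0}}$ times a polynomial in $\nu$ over $\CC[[p]]$. Hence $\exp_\star(-\nu S)\in\mathcal G$. By Laplace's method, the required expansion is
\begin{equation}\label{eq:laplace}
\frac3{4\pi^2}\int\exp_\star(-\nu S)\,dp .
\end{equation}

Let $R$ be a homogeneous polynomial in $p,\eta$ of degree $j\ge3$. The derivation $\eta^{-1}[R,\cdot\,]$ raises degrees by $j-2$ and does not lower the power of $\eta$. Its exponential is therefore an automorphism for $\star$ which preserves $\mathcal G$. It also preserves the integral, since a Moyal commutator is a sum of derivatives. It changes the degree $j$ part of $S$ by $\sqrt3\,\eta^{-1}[R,I]$, and it leaves the lower parts alone.

Now $\eta^{-1}[\,\cdot\,,I]$ is a multiple of the infinitesimal rotation. It is semisimple, and its kernel consists of the $\star$-polynomials in $I$ and $\eta$. Treating $j=3,4,\dots$ in turn, we may thus replace $S$ in \eqref{eq:laplace} by a $\star$-series $s(I)$ of the stated form.

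Finally, Mehler's formula reads
\[
\exp_\star(-yI)=\frac{\exp\big(-2I\eta^{-1}\tanh(y\eta/2)\big)}{\cosh(y\eta/2)},
\qquad\text{so}\qquad
\int\exp_\star(-yI)\,dp=2\pi\sum_{j\ge0}\frac{\beta_j\eta^jy^{j-1}}{j!}.
\]
The last series is $2\pi$ times the bracket in \eqref{eq:EM}, with $e^{-\nu s(I)}$ replaced by $e^{-yI}$. Differentiating in $y$ extends this identity to $I^ke^{-yI}$ for all $k$. Taking $y=\sqrt3\,\nu$ and summing the expansion of $e^{-\nu(s-\sqrt3I)}$ gives \eqref{eq:EM}.
\end{proof}

We write $\equiv$ for equality modulo $\CC[[w,\eta]]$. For $j\ge0$ define
\[
\mathcal L(\nu^j)=\frac{j!}{w^{j+1}},\qquad \mathcal L(\nu^{-j-1})=-\frac{(-w)^j}{j!}\log w .
\]
These are the singular parts at $w=0$ of $\sum_{n\ge1}n^je^{-nw}$ and $\sum_{n\ge1}n^{-j-1}e^{-nw}$. Under $\mathcal L$, multiplication by $\nu$ becomes $-\partial_w$ modulo power series.

We have $A=\sum_n27^{-n}N(n,n,n)e^{-nw}$. By \eqref{eq:A0}, each $\eta$-coefficient of $A$ is a meromorphic function plus a holomorphic multiple of $\log w$. A remainder $O(n^{-k})$ in the coefficients contributes a function of class $C^{k-2}$ on $w\ge0$. Hence $A$ is congruent to the image of \eqref{eq:EM} under $\mathcal L$.

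Define $\tilde a(w)\in\CC[[w,\eta]]$ by $s(-\tilde a(w))=-w$. Then $w+s(I)$ is $I+\tilde a(w)$ times a unit of $\CC[[w,I,\eta]]$. Taking logarithmic derivatives in $w$, we see that
\[
\mathcal L\big(e^{-\nu s(I)}\big)=\frac1{w+s(I)}\qquad\text{and}\qquad\frac{\tilde a'(w)}{I+\tilde a(w)}
\]
differ by an element of $\CC[[w,I,\eta]]$. As $\beta_j=0$ for odd $j$, the $j$th term of the sum in \eqref{eq:EM}, with its sign, is mapped to $\beta_j\eta^j\tilde a'/(j\tilde a^j)$.

In the integral substitute $s(I)=s(0)+y$. It becomes
\[
e^{-\nu s(0)}\int_0^\infty e^{-\nu y}\,\tilde a'(-s(0)-y)\,dy .
\]
By definition, $\mathcal L$ maps $\int_0^\infty e^{-\nu y}g(y)\,dy$ to $-g(-w)\log w$. The factor $e^{-\nu s(0)}$ shifts $w$ by $s(0)$. The image of the integral is therefore $-\tilde a'(w)\log(w+s(0))\equiv-\tilde a'\log\tilde a$. Altogether,
\[
-\partial_wt=A\equiv\frac3{2\pi}\,\tilde a'\Big(-\log\tilde a+\sum_{r\ge1}\frac{\beta_{2r}\eta^{2r}}{2r\,\tilde a^{2r}}\Big).
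\]
Integration in $w$, with $\eta^2=-\hbar^2$, gives \eqref{eq:gap} with $\tilde a$ in place of $a$ and with a formal power series $h$.

It remains to identify $\tilde a$. By \eqref{eq:conn} and \eqref{eq:A0}, $t_0$ equals $\frac3{2\pi}a_0\log w$ plus a holomorphic function. So the coefficient of $\log w$ in $t=\mu(\vartheta)t_0$ is $\frac3{2\pi}a$, and comparison gives $\tilde a=a$. All terms of \eqref{eq:gap} other than $h$ now have convergent $\hbar$-coefficients, so the same holds for $h$. Since $a_0=w/\sqrt3+O(w^2)$, we may write $h$ in terms of $a$, with holomorphic coefficients.

The formula for $F^c_r$ follows by integrating in $a$, because $(-1)^r\beta_{2r}=(1-2^{1-2r})|\mathsf B_{2r}|$. \qed

\section{Conclusion}

The Poincar\'e polynomials of Le Potier's moduli spaces are determined by the area distribution of closed walks with three steps. From this we have derived a logistic limit law for their Betti numbers and the conifold gap in the Nekrasov--Shatashvili limit. At the level of leading moments, the cohomological degree in $\mathcal M_{d,\chi}$ behaves like twice the area of a closed walk with $\kappa d\log d$ steps of each kind.

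Our argument for the local formula \eqref{eq:local} rests on monotonicity and does not cover $x=0$. That case would require estimates for $q$ on the whole unit circle. Other toric del Pezzo surfaces should lead to walks with other step sets, but we have not treated them.

\begin{thebibliography}{99}

\bibitem{ACDKV} M. Aganagic, M. Cheng, R. Dijkgraaf, D. Krefl, C. Vafa, Quantum geometry of refined topological strings, \emph{J. High Energy Phys.} \textbf{11} (2012), 019.

\bibitem{Bou} P. Bousseau, Scattering diagrams, stability conditions, and curve counting on $\PP^2$, \emph{J. Algebraic Geom.} \textbf{31} (2022), 593--686.

\bibitem{BFGW} P. Bousseau, H. Fan, S. Guo, L. Wu, Holomorphic anomaly equation for $(\PP^2,E)$ and the Nekrasov--Shatashvili limit of local $\PP^2$, \emph{Forum Math. Pi} \textbf{9} (2021), e3.

\bibitem{Bri} A. Brini, The conifold gap for local $\PP^2$, preprint (2025).

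\bibitem{CPS} M. Carl, M. Pumperla, B. Siebert, A tropical view on Landau--Ginzburg models, \emph{Acta Math. Sin. (Engl. Ser.)} \textbf{40} (2024).

\bibitem{CK} J. Choi, Y.-H. Kiem, Asymptotic distribution of the Betti numbers of $\overline{\mathcal M}_{0,n}$, arXiv:2601.08369.

\bibitem{DK} C. Doran, M. Kerr, Algebraic $K$-theory of toric hypersurfaces, \emph{Commun. Number Theory Phys.} \textbf{5} (2011), 397--600.

\bibitem{FS} P. Flajolet, R. Sedgewick, \emph{Analytic Combinatorics}, Cambridge University Press (2009).

\bibitem{GRZZ} T. Gr\"afnitz, H. Ruddat, E. Zaslow, B. Zhou, Enumerative geometry of quantum periods, preprint (2025).

\bibitem{HRV} T. Hausel, F. Rodriguez-Villegas, Cohomology of large semiprojective hyperk\"ahler varieties, \emph{Ast\'erisque} \textbf{370} (2015), 113--156.

\bibitem{HK} M.-x. Huang, A. Klemm, Direct integration for general $\Omega$ backgrounds, \emph{Adv. Theor. Math. Phys.} \textbf{16} (2012), 805--849.

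\bibitem{HKRS} M.-x. Huang, A. Klemm, J. Reuter, M. Schiereck, Quantum geometry of del Pezzo surfaces in the Nekrasov--Shatashvili limit, \emph{J. High Energy Phys.} \textbf{02} (2015), 031.

\bibitem{KZ} A. Klemm, E. Zaslow, Local mirror symmetry at higher genus, arXiv:hep-th/9906046.

\bibitem{KW} D. Krefl, J. Walcher, Extended holomorphic anomaly in gauge theory, \emph{Lett. Math. Phys.} \textbf{95} (2011), 67--88.

\bibitem{LP} J. Le Potier, Faisceaux semi-stables de dimension 1 sur le plan projectif, \emph{Rev. Roumaine Math. Pures Appl.} \textbf{38} (1993), 635--678.

\bibitem{Levy} P. L\'evy, Wiener's random function, and other Laplacian random functions, \emph{Proc. Second Berkeley Symposium} (1951), 171--187.

\bibitem{MS} D. Maulik, J. Shen, Cohomological $\chi$-independence for moduli of one-dimensional sheaves and moduli of Higgs bundles, \emph{Geom. Topol.} \textbf{27} (2023), 1539--1586.

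\bibitem{MN} J. Mingo, A. Nica, On the distribution of the area enclosed by a random walk on $\ZZ^2$, \emph{J. Combin. Theory Ser. A} \textbf{84} (1998), 55--86.

\bibitem{Rei} M. Reineke, Cohomology of noncommutative Hilbert schemes, \emph{Algebr. Represent. Theory} \textbf{8} (2005), 541--561.

\bibitem{Sch} U. Schwerdtfeger, Limit laws for discrete excursions and meanders and linear functional equations with a catalytic variable, arXiv:1105.5175.

\bibitem{Sj} J. Sj\"ostrand, Semi-excited states in nondegenerate potential wells, \emph{Asymptotic Anal.} \textbf{6} (1992), 29--43.

\bibitem{Yuan} Y. Yuan, Sheaves on non-reduced curves in a projective surface, \emph{Sci. China Math.} \textbf{66} (2023), 237--250.

\end{thebibliography}

\end{document}
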